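\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{defx}[thmx]{Definition}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{propx}[thmx]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\col}{\mathsf{col}}

\title[Hyperbolic groups with a compact open subgroup]{Hyperbolic groups with a compact open subgroup, Incoherence and Quasi-isometric classification}
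\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are continuum many hyperbolic totally disconnected locally compact groups with pairwise non-homeomorphic boundaries. They are unimodular, they act geometrically on CAT(0) cube complexes, and they can be chosen one-ended or abstractly simple. All but countably many of them are not quasi-isometric to any finitely generated group. The same construction has consequences for discrete groups:
\begin{itemize}
\item there is a hyperbolic group $H$ such that no algorithm decides whether a given hyperbolic group is quasi-isometric to $H$;
\item no algorithm decides whether two hyperbolic groups are commensurable;
\item two compact special cube complexes with the same universal cover need not have a common finite cover, contrary to a conjecture of Haglund.
\end{itemize}
The proofs combine incoherent small cancellation groups with a reflection construction that records a graph, up to isomorphism, in the topology of a Gromov boundary.
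\end{abstract}

\maketitle

\section{Introduction}

Much of the geometric theory of finitely generated groups has been transferred to locally compact groups with a compact open subgroup. This article examines how much new negatively curved geometry the larger class contains, and what it reveals about discrete groups.

Topological groups are Hausdorff, and TDLC abbreviates totally disconnected and locally compact. An action by automorphisms on a graph or a cube complex is \emph{geometric} if it has finitely many orbits of cells and its vertex stabilizers are compact and open. A \emph{Cayley-Abels graph} of $G$ is a connected simplicial graph with a geometric $G$-action; such a graph is locally finite. A compactly generated TDLC group has a vertex-transitive Cayley-Abels graph, and all its Cayley-Abels graphs are quasi-isometric~\cite{KM08}. The group is \emph{hyperbolic} if these graphs are, and then $\partial G$ denotes their Gromov boundary. Hyperbolic TDLC groups are compactly presented, and they have been studied in~\cite{BMW12,CCMT15,ACCM23,DMT26}. Arora and Mart\'inez-Pedroza~\cite{AM23} developed the relative theory and applied it to coherence; see also~\cite{MT26}.

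There are only countably many discrete hyperbolic groups, because they are finitely presented. Our main result shows that compact presentability imposes no such bound, even on the topology of the boundary.

\begin{thmx}[Continuum many boundaries]\label{thmX:main}
There is a family of continuum many hyperbolic TDLC groups whose boundaries are pairwise non-homeomorphic. Each of them is unimodular and acts geometrically on a CAT(0) cube complex. The family can be chosen to consist of one-ended groups, and it can also be chosen to consist of abstractly simple groups.
\end{thmx}

\begin{corx}\label{corX:main}
The following statements hold.
\begin{enumerate}
\item There are continuum many quasi-isometry classes of locally finite vertex-transitive hyperbolic graphs, and of compactly presented simple TDLC groups.
\item There is a one-ended unimodular hyperbolic TDLC group that is not quasi-isometric to any finitely generated group.
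\end{enumerate}
\end{corx}

De la Salle and Tessera~\cite{ST19} constructed continuum many isomorphism classes of large-scale simply connected, locally finite, vertex-transitive graphs. Their graphs are quasi-isometric to one another, and they asked whether there are uncountably many quasi-isometry classes. Hyperbolic graphs are large-scale simply connected, so the first statement answers this question.

The second statement concerns the question of Woess on whether every locally finite vertex-transitive graph is quasi-isometric to a Cayley graph. Eskin, Fisher and Whyte~\cite{EFW12} gave a negative answer using Diestel-Leader graphs, which are not hyperbolic. In the connected setting there are amenable hyperbolic groups with no discrete model, but a non-elementary amenable hyperbolic TDLC group is quasi-isometric to a regular tree; see~\cite{CCMT15,Co18}. To our knowledge, no hyperbolic counterexample to the question of Woess was known.

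\subsection{Discrete hyperbolic groups}

The isomorphism problem for discrete hyperbolic groups is solvable, by work of Sela~\cite{Se95}, Dahmani and Groves~\cite{DGr08}, and Dahmani and Guirardel~\cite{DG11}. Their classification up to quasi-isometry behaves differently.

\begin{thmx}[The quasi-isometry problem]\label{thmX:QI}
There are a torsion-free discrete hyperbolic group $H$ and a recursive sequence of finite presentations of torsion-free hyperbolic groups $H_n$ such that the sets
\[\{n \mid H_n \text{ is quasi-isometric to } H\} \quad\text{and}\quad \{n \mid \partial H_n \text{ is homeomorphic to } \partial H\}\]
coincide and are not recursively enumerable.
\end{thmx}

Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. Special cube complexes are understood in the sense of Haglund and Wise~\cite{HW08}.

\begin{thmx}[Common covers and commensurability]\label{thmX:comm}
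The following statements hold.
\begin{enumerate}
\item There are two compact connected special cube complexes with isomorphic universal covers whose fundamental groups are hyperbolic and not commensurable. In particular, they have no common finite cover.
\item No algorithm decides, from finite presentations, whether two torsion-free hyperbolic groups are commensurable. This remains true for pairs of groups acting geometrically on a common CAT(0) cube complex.
\end{enumerate}
\end{thmx}

Leighton~\cite{Le82} proved that finite graphs with a common universal cover have a common finite cover. The analogous statement fails for square complexes covered by a product of trees~\cite{BuMo00,Wi07}. Haglund conjectured that it holds for compact special cube complexes; see~\cite{BS22,Wo23} for the conjecture, and~\cite{Ha06,Wo23,Sh24} for cases where it is true. The first statement disproves it. A companion of Leighton's theorem, due to Bass and Kulkarni~\cite{BK90}, says that a locally finite tree with a cocompact unimodular automorphism group admits a uniform lattice. The groups behind Corollary~\ref{corX:main}(2) show that this also fails for hyperbolic CAT(0) cube complexes.

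A class of finitely presented groups with solvable isomorphism problem and unsolvable commensurability problem was constructed by Arzhantseva, Lafont and Minasyan~\cite{ALM14}. By the second statement, hyperbolic groups form such a class. All groups in Theorems~\ref{thmX:QI} and~\ref{thmX:comm} are virtually special, hence residually finite. In particular, these results do not depend on the recently announced hyperbolic group that is not residually finite~\cite{OA26}.

\subsection{Reflection extensions}

The three theorems rely on a single construction, which makes the combinatorics of a graph visible at large scale. Its input is the following.

\begin{defx}[Admissible quadruple]\label{defX:admissible}
A quadruple $(G,X,Z,\pi)$ is \emph{admissible} if
\begin{enumerate}
\item $G$ is a TDLC group, possibly discrete;
\item $Z$ is a hyperbolic CAT(0) cube complex with a geometric $G$-action, and no subspace of $\partial Z$ is homeomorphic to the $2$-sphere;
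\item $X$ is a Cayley-Abels graph of $G$ with at least one edge, endowed with a $G$-invariant orientation of its edges;
\item every edge of $X$ lies in a triangle, and any two triangles are joined by a sequence of triangles in which consecutive terms share an edge;
\item $\pi\colon V(X)\to V(Z)$ is a $G$-equivariant map between the vertex sets.
\end{enumerate}
\end{defx}

To such a quadruple we associate a right-angled Coxeter group $W$, usually of infinite rank, on which $G$ acts by permuting the generators. The TDLC group $\widehat G=W\rtimes G$ is called the \emph{reflection extension} of the quadruple.

\begin{thmx}[Geometry of reflection extensions]\label{thmX:geometry}
The reflection extension $\widehat G$ of an admissible quadruple acts geometrically on a hyperbolic CAT(0) cube complex. It is one-ended, it is hyperbolic relative to $\{G\}$ in the sense of~\cite{AM23}, and it is unimodular if $G$ is.
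\end{thmx}

\begin{thmx}[Rigidity of reflection extensions]\label{thmX:rigidity}
Let $(G_i,X_i,Z_i,\pi_i)$ be an admissible quadruple for $i=1,2$.
\begin{enumerate}
\item If $\partial\widehat G_1$ and $\partial\widehat G_2$ are homeomorphic, then $X_1$ and $X_2$ are isomorphic as unoriented graphs.
\item If $\widehat G_1$ and $\widehat G_2$ are discrete and commensurable, then some such isomorphism is equivariant with respect to an isomorphism between finite index subgroups of $G_1$ and $G_2$.
\end{enumerate}
\end{thmx}

The construction is a version of the reflection group trick of Davis~\cite[Ch.~11]{Da08}. For discrete $G$, semidirect products of this kind are known as graph-wreath products~\cite{KrMa16}. The idea of recognizing the pieces of a hyperbolic space through the spheres in its boundary appears in work of Kapovich and Kleiner~\cite{KK00} and of Lafont~\cite{La04}.

\subsection{Incoherence and the proof of Theorem~\ref{thmX:main}}

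A discrete group is \emph{incoherent} if it has a finitely generated subgroup that is not finitely presented. The construction of Rips~\cite{Ri82} provides incoherent $C'(1/6)$ groups, and their subgroups supply the graphs to which we apply Theorem~\ref{thmX:rigidity}.

\begin{propx}\label{propX:graphs}
There are a discrete hyperbolic group $\Gamma$, generated by elements of finite order, and continuum many admissible quadruples $(G_\lambda,X_\lambda,Z,\pi_\lambda)$ such that:
\begin{enumerate}
\item each $G_\lambda$ has a compact open normal subgroup with quotient $\Gamma$;
\item the unoriented graphs $X_\lambda$ are pairwise non-isomorphic.
\end{enumerate}
\end{propx}

The graphs are built from double covers of the cosets of a finitely generated subgroup $K\leq\Gamma$ with $H^2(K;\Z/2)$ infinite. This mechanism is due to de la Salle and Tessera~\cite{ST19}, and a finite analog underlies the graphs of Cai, F\"urer and Immerman~\cite{CFI92}. By itself it produces no new large-scale geometry, since every $X_\lambda$ is quasi-isometric to $\Gamma$. We do not know whether coherent hyperbolic TDLC groups fall into countably many quasi-isometry classes.

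We end the introduction by assembling these statements.

\begin{proof}[Proof of Theorem~\ref{thmX:main} and Corollary~\ref{corX:main}]
Consider the quadruples of Proposition~\ref{propX:graphs}. Each $G_\lambda$ is unimodular because it has a compact open normal subgroup. By Theorem~\ref{thmX:geometry}, each $\widehat G_\lambda$ is a one-ended unimodular hyperbolic TDLC group acting geometrically on a CAT(0) cube complex. By Theorem~\ref{thmX:rigidity}, the boundaries of these groups are pairwise non-homeomorphic. The simple groups are obtained from them in Proposition~\ref{prop:simple}.

A quasi-isometry of hyperbolic graphs induces a homeomorphism of boundaries, which gives the first part of the corollary. A finitely generated group quasi-isometric to $\widehat G_\lambda$ is hyperbolic, hence finitely presented. Therefore such a group exists for at most countably many $\lambda$.
\end{proof}

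\subsection*{Organization}
Six sections follow. Section~\ref{sec:connections} constructs the graphs used in all the applications, and the others prove the statements above as indicated in the table.

\begin{center}
\begin{tabular}{|l c l|}
\hline
Theorem~\ref{thmX:geometry} & Section~\ref{sec:extension} & Theorem~\ref{thm:geometry}\\
\hline
Theorem~\ref{thmX:rigidity} & Section~\ref{sec:boundary} & Theorem~\ref{thm:sheets} and Corollary~\ref{cor:rigidity}\\
\hline
Proposition~\ref{propX:graphs} & Section~\ref{sec:continuum} & Proposition~\ref{prop:continuum} and Lemma~\ref{lem:incoherent}\\
Theorem~\ref{thmX:main}, simple groups & & Proposition~\ref{prop:simple}\\
\hline
Theorem~\ref{thmX:QI} & Section~\ref{sec:QI} & Theorem~\ref{thm:QI}\\
\hline
Theorem~\ref{thmX:comm} & Section~\ref{sec:comm} & Theorem~\ref{thm:comm}\\
\hline
\end{tabular}
\end{center}

\section{Reflection extensions}\label{sec:extension}

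In this section we define the reflection extension of an admissible quadruple $(G,X,Z,\pi)$ and prove Theorem~\ref{thmX:geometry}. Standard facts on Coxeter groups and cube complexes can be found in~\cite{Da08}.

Fix, for the whole article, a flag triangulation $P$ of the $2$-sphere with no induced $4$-cycle, and four vertices $a^-,b^-,a^+,b^+$ of $P$ at pairwise distance at least three. For instance, subdivide each face of the icosahedron in the standard way into $100$ triangles, and take four of the original vertices. By Andreev's theorem~\cite{An70}, the right-angled Coxeter group with nerve $P$ is a cocompact reflection group of $\mathbb H^3$. Hence it is one-ended and its boundary is a $2$-sphere.

\begin{definition}[The nerve]
Take two vertices $a_x,b_x$ for each vertex $x$ of $X$. For each edge $e$ of $X$, oriented from $x$ to $y$, take a copy $P_e$ of $P$ and identify its vertices $a^-,b^-,a^+,b^+$ with $a_x,b_x,a_y,b_y$ respectively. Let $L$ be the resulting simplicial complex and let $S$ be its vertex set. Write
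\[S_x=\{a_x,b_x\},\qquad S_e=V(P_e),\qquad S_0=\bigcup_{x\in V(X)}S_x.\]
The elements of $S_0$ are called \emph{marked}.
\end{definition}

The group $G$ acts on $L$, with $g$ sending $P_e$ to $P_{ge}$ by the identity of $P$. This action is geometric and $L$ is locally finite. For distinct edges $e$ and $e'$, the set $S_e\cap S_{e'}$ equals $S_x$ if they share a vertex $x$, and is empty otherwise.

\begin{lemma}\label{lem:nerve}
The complex $L$ is flag and has no induced $4$-cycle. No two marked vertices are adjacent, and each $P_e$ is a full subcomplex. If $T$ is one of the sets $S_x$ or $S_e$, then every common neighbor of two distinct elements of $T$ belongs to $T$.
\end{lemma}
\begin{proof}
Each edge and each unmarked vertex of $L$ lies in exactly one $P_e$, and the marked vertices of $P_e$ are at distance at least three in $P_e$. Hence two distinct marked vertices are not adjacent and have no common neighbor, while all neighbors of an unmarked vertex of $P_e$ lie in $P_e$. This proves the last two sentences. An embedded cycle that is not contained in a single $P_e$ contains at least two arcs joining distinct marked vertices, so it has length at least six. This proves the first.
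\end{proof}

Let
\[W=\langle S\mid s^2 \text{ for } s\in S,\ [s,t] \text{ for each edge } \{s,t\} \text{ of } L\rangle,\]
and for $T\subseteq S$ let $W_T$ be the subgroup generated by $T$. The \emph{Davis complex} $\Sigma$ is the CAT(0) cube complex with vertex set $W$ whose cubes are the cosets $wW_\sigma$, where $\sigma$ is a possibly empty simplex of $L$, called the \emph{type} of the cube. Each $W_T$ spans a convex subcomplex $\Sigma_T$.

For an edge $e=\{x,y\}$ of $X$, let $Z_e$ be the smallest convex subcomplex of $Z$ containing $\pi(x)$ and $\pi(y)$. It is finite. Define
\[Z_s=\{\pi(x)\} \text{ if } s\in S_x,\qquad Z_s=Z_e \text{ if } s\in S_e\setminus S_0,\qquad Z_\sigma=\bigcap_{s\in\sigma}Z_s,\]
with $Z_\emptyset=Z$. A simplex of $L$ has at most one marked vertex, so each $Z_\sigma$ is $Z$, some $Z_e$, or a single vertex.

\begin{definition}[Reflection extension]
The \emph{reflection extension} is the group $\widehat G=W\rtimes G$ with the product topology, where $W$ is discrete. Its \emph{cube complex} is the subcomplex
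\[U=\bigcup\ \{\,q\times Z_\sigma \mid q \text{ is a cube of } \Sigma \text{ of type } \sigma\,\}\ \subseteq\ \Sigma\times Z,\]
on which $\widehat G$ acts by $(w,g)\cdot(w',z)=(w\,g(w'),gz)$.
\end{definition}

Elements of $W$ have open $G$-stabilizers, so $\widehat G$ is a TDLC group containing $G$ as an open subgroup. The vertex set of $U$ is $W\times V(Z)$. An edge from $(w,z)$ to $(ws,z)$, which exists exactly when $z\in Z_s$, is said to have \emph{label} $s$. The remaining edges are \emph{unlabeled}, and they lie in the copies $\{w\}\times Z$ of $Z$.

\begin{remark}\label{rem:natural}
The group $W$ depends only on the oriented graph $X$, and $U$ depends only on $(X,Z,\pi)$. An orientation preserving isomorphism $X_1\to X_2$ that covers an isomorphism $Z_1\to Z_2$ induces isomorphisms $W_1\to W_2$ and $U_1\to U_2$.
\end{remark}

\begin{theorem}\label{thm:geometry}
Let $(G,X,Z,\pi)$ be an admissible quadruple.
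\begin{enumerate}
\item $U$ is a locally finite hyperbolic CAT(0) cube complex, and the $\widehat G$-action on it is geometric.
\item $\widehat G$ is one-ended, and it is unimodular if $G$ is.
\item $\widehat G$ is hyperbolic relative to $\{G\}$.
\end{enumerate}
\end{theorem}

\subsection{Non-positive curvature}

For $T\subseteq S$ and a convex subcomplex $B\subseteq Z$ containing $Z_s$ for every $s\in T$, let
\[U(T,B)=U\cap(\Sigma_T\times B).\]

\begin{lemma}\label{lem:CAT0}
The complex $U$ is locally finite and CAT(0), and $\widehat G$ acts on it geometrically. Each $U(T,B)$ is a convex subcomplex.
\end{lemma}
\begin{proof}
For $z\in V(Z)$ and $s\in S$, the set $\{g\in G\mid z\in gZ_s\}$ is compact, so it meets finitely many cosets of the open subgroup $G_s$. There are finitely many $G$-orbits in $S$, so $z$ belongs to $Z_s$ for only finitely many $s$. Since $Z$ is locally finite, so is $U$. There are finitely many $\widehat G$-orbits of vertices, and the stabilizer of $(1,z)$ is $G_z$. Hence the action is geometric.

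Over the interior of a cube of type $\sigma$, the projection $U\to\Sigma$ is a product with fiber the contractible complex $Z_\sigma$. By induction over the skeleta of $\Sigma$, this projection is a homotopy equivalence. Thus $U$ is simply connected.

Consider a set of edges at a vertex $(w,z)$ that pairwise span squares of $U$. Their labels form a simplex $\sigma$, because $L$ is flag. The unlabeled ones span a cube $c$ of $Z$, because $Z$ is CAT(0). For $s\in\sigma$, all edges of $c$ at $z$ lie in the convex subcomplex $Z_s$, and so $c\subseteq Z_\sigma$. Therefore the given edges span a cube of $U$. Links are flag, and $U$ is CAT(0).

The subcomplex $U(T,B)$ is connected. It contains a cube of $U$ whenever it contains a vertex of the cube and all its edges at that vertex. So it is locally convex, hence convex.
\end{proof}

\subsection{Hyperbolicity}

An \emph{$n$-grid} is an isometrically embedded copy, in the $1$-skeleton, of the product of two paths of length $n$. We use the following criterion: the $1$-skeleton of a CAT(0) cube complex is hyperbolic if and only if, for some $n$, it contains no $n$-grid~\cite{CDEHV08,Ge19}.

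\begin{lemma}\label{lem:hyperbolic}
The $1$-skeleta of $\Sigma$ and $U$ are hyperbolic.
\end{lemma}
\begin{proof}
Consider an $n$-grid in either complex. Its $4$-cycles bound squares, and opposite sides of a square have the same label or are both unlabeled. Hence every horizontal label is adjacent in $L$ to every vertical label. As $L$ is flag and has no induced $4$-cycle, we can assume that the horizontal labels form a possibly empty simplex $\sigma$ of some $P_e$. In $\Sigma$, this places the bottom side of the grid in a cube, so $n\leq3$.

Suppose that the grid is in $U$. Let $D$ bound the diameters of the finite complexes $U(\sigma,Z_e)$, over all edges $e$ and all simplices $\sigma$ of $P_e$. Assume $n>3D$. The labeled edges of the bottom side all lie in one translate of $U(\sigma,Z_e)$. Therefore this side contains a path of $m\geq(n-D)/2>D$ unlabeled edges. Consider the part of the grid above this path. If one of its rows had vertical label $s$, then all vertical edges of that row would project to the same edge of $\Sigma$. They would lie in one translate of some $U(\{s\},Z_{e'})$, contradicting $m>D$. Hence this part of the grid lies in a copy of $Z$, and $Z$ contains an $m$-grid. Since $Z$ is hyperbolic, $m$ is bounded, and so is $n$.
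\end{proof}

\subsection{Proof of Theorem~\ref{thm:geometry}}

The first statement is given by Lemmas~\ref{lem:CAT0} and~\ref{lem:hyperbolic}.

A compactly generated TDLC group with more than one end acts on a tree without inversions, with compact open edge stabilizers, and with no fixed vertex~\cite{Ab74,KM08}. Suppose that $\widehat G$ has such an action. The discrete subgroup $W$ acts with finite edge stabilizers, so each of its infinite subgroups fixes at most one vertex. Each $W_{S_e}$ is one-ended, so it fixes a vertex. If $e$ and $e'$ share a vertex $x$, then $W_{S_e}$ and $W_{S_{e'}}$ both contain the infinite dihedral group $W_{S_x}$, and their fixed vertices agree. Since $X$ is connected, $W$ fixes a unique vertex. This vertex is fixed by $\widehat G$ because $W$ is normal, a contradiction. As $\widehat G$ is not compact, it is one-ended.

The modular function of $\widehat G$ restricts to that of the open subgroup $G$, and it is trivial on involutions. Since $G\cup S$ generates $\widehat G$, the second statement follows.

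For the third statement we need a fine hyperbolic Cayley-Abels graph of $\widehat G$ with respect to $\{G\}$, in the terminology of~\cite{AM23}. The action on the $1$-skeleton of $\Sigma$ is vertex-transitive with stabilizer $G$, has finitely many orbits of edges, and has compact open edge stabilizers. This graph is hyperbolic by Lemma~\ref{lem:hyperbolic}. An embedded cycle in the Cayley graph of a free product lies in a coset of one factor, so the labels of an embedded cycle of $\Sigma$ span a connected subcomplex of $L$. Since $L$ is locally finite, each edge lies in finitely many embedded cycles of each length. This is fineness~\cite[Prop.~2.1]{Bo12}. \qed

\section{Recovering a graph from the boundary}\label{sec:boundary}

The main result of this section, Theorem~\ref{thm:sheets}, describes $X$ purely in terms of the topology of $\partial U$. It uses the following invariant of topological spaces.

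\begin{definition}[Sheets]
A \emph{sphere} in a topological space is a subspace homeomorphic to the $2$-sphere. A \emph{triangle of spheres} is a set of three spheres that intersect pairwise and have no common point. Its \emph{corners} are the three pairwise intersections. Declare two triangles of spheres related if they have at least two corners in common. A \emph{sheet} is a class of the equivalence relation that this generates. The \emph{graph of a sheet} has as vertices the corners of its triangles, and two distinct corners are adjacent if they belong to one of these triangles.
\end{definition}

Let $(G,X,Z,\pi)$ be admissible. For a set $A$ of vertices of a hyperbolic graph, $\Lambda A$ denotes its set of accumulation points in the boundary. For a finite $T\subseteq S$ and $w\in W$, write $\Lambda(wW_T)$ for the limit set of $wW_T\times\{z\}$ in $\partial U$, which does not depend on $z$. The group $W_T$ acts geometrically on the convex subcomplex $U(T,B)$ for a suitable finite $B$, so $\Lambda(wW_T)$ is homeomorphic to $\partial W_T$. In particular, $\Lambda(wW_{S_e})$ is a sphere and $\Lambda(wW_{S_x})$ is a pair of points.

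\begin{theorem}\label{thm:sheets}
There is a bijection $w\mapsto\mathcal S_w$ from $W$ to the set of sheets of $\partial U$ such that $x\mapsto\Lambda(wW_{S_x})$ is an isomorphism from $X$ to the graph of $\mathcal S_w$. The element $(w,g)\in\widehat G$ sends $\mathcal S_{w'}$ to $\mathcal S_{wg(w')}$. In particular, the stabilizer of $\mathcal S_1$ is $G$, and the isomorphism from $X$ to the graph of $\mathcal S_1$ is $G$-equivariant.
\end{theorem}

\begin{corollary}\label{cor:rigidity}
Both statements of Theorem~\ref{thmX:rigidity} hold.
\end{corollary}
\begin{proof}
A homeomorphism sends sheets to sheets and induces isomorphisms of their graphs. This gives the first statement. An isomorphism $\theta\colon H_1\to H_2$ between finite index subgroups $H_i\leq\widehat G_i$ induces a $\theta$-equivariant homeomorphism $h\colon\partial U_1\to\partial U_2$. After composing $h$ with an element of $W_2$, and conjugating $\theta$ and $H_2$ accordingly, $h$ sends the sheet $\mathcal S_1$ of $\partial U_1$ to the sheet $\mathcal S_1$ of $\partial U_2$. Then $\theta(H_1\cap G_1)=H_2\cap G_2$, and the induced isomorphism $X_1\to X_2$ is equivariant for this restriction of $\theta$.
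\end{proof}

The proof of Theorem~\ref{thm:sheets} has three steps: we find all spheres, compute their intersections, and list the triangles.

\subsection{Spheres in the boundary}

A set of vertices of a graph is \emph{convex} if it contains the vertices of every geodesic joining two of its elements.

\begin{lemma}\label{lem:tree}
Let $Y$ be a connected locally finite hyperbolic graph, let $\mathcal T$ be a tree, and let $\tau\colon V(Y)\to V(\mathcal T)$ be a map. Suppose that for each edge $\epsilon$ of $\mathcal T$ there is a convex set $E_\epsilon\subseteq V(Y)$ such that
\begin{enumerate}
\item $\Lambda E_\epsilon$ is totally disconnected, and $\tau(E_\epsilon)$ consists of endpoints of $\epsilon$;
\item every path of $Y$ whose endpoints are sent by $\tau$ to different sides of $\epsilon$ meets $E_\epsilon$.
\end{enumerate}
For $v\in V(\mathcal T)$ let $Y_v=\tau^{-1}(v)\cup\bigcup_{\epsilon\ni v}E_\epsilon$. Then every sphere in $\partial Y$ is contained in some $\Lambda Y_v$.
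\end{lemma}
\begin{proof}
Let $O$ be a sphere. The preimages of the two sides of an edge $\epsilon$ partition $V(Y)$ into sets $A_\epsilon$ and $B_\epsilon$. Their limit sets are closed and cover $\partial Y$. If $a_n\in A_\epsilon$ and $b_n\in B_\epsilon$ converge to the same point $\xi$, then geodesics from $a_n$ to $b_n$ meet $E_\epsilon$ at vertices converging to $\xi$. Hence
\begin{equation}\label{eq:sides}
\Lambda A_\epsilon\cap\Lambda B_\epsilon\subseteq\Lambda E_\epsilon .
\end{equation}
The complement of a closed totally disconnected subset of the $2$-sphere is connected and dense~\cite[Ch.~IV]{HuWa41}. Therefore $O$ is contained in exactly one of the two limit sets. Choose the notation so that $O\subseteq\Lambda A_\epsilon$, and orient $\epsilon$ towards the corresponding side. Following oriented edges, we either trace an infinite ray or reach a vertex with no outgoing edge.

Suppose that there is an infinite oriented ray $\epsilon_1,\epsilon_2,\ldots$, and write $A_n$ and $E_n$ for the corresponding sets. The $A_n$ are nested with empty intersection, and $A_n\cup E_n\subseteq A_{n-1}$. By hypothesis (2) and convexity of $E_n$, a geodesic with endpoints in $A_n$ lies in $A_n\cup E_n$. Fix two distinct points of $O$. Both are limits of vertices of $A_n$, so one of these geodesics meets a ball that does not depend on $n$. This finite ball meets every $A_n$, a contradiction.

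Hence there is a vertex $v$ with no outgoing edge. Suppose that $\xi\in O\setminus\Lambda Y_v$. A geodesic ray to $\xi$ has a subray disjoint from $Y_v$. The first vertex of this subray belongs to $B_\epsilon$ for some edge $\epsilon$ at $v$. The subray avoids $E_\epsilon$, so it stays in $B_\epsilon$. Then~\eqref{eq:sides} gives $\xi\in\Lambda E_\epsilon\subseteq\Lambda Y_v$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:spheres}
The spheres in $\partial U$ are exactly the sets $\Lambda(wW_{S_e})$.
\end{proposition}
\begin{proof}
For an edge $e=\{x,y\}$ of $X$ let $T_e=S_x\cup S_y$. The presentation of $W$ exhibits it as the fundamental group of a star-shaped tree of groups. The central group is $W_{S_0}$, and for each $e$ there is a leaf with group $W_{S_e}$, attached along $W_{T_e}$. Let $\mathcal T$ be the Bass-Serre tree and define $\tau(w,z)=wW_{S_0}$. For the edge $\epsilon=wW_{T_e}$ let
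\[E_\epsilon=wW_{T_e}\times V(Z_e).\]
This is the vertex set of the convex subcomplex $wU(T_e,Z_e)$. Its limit set is a Cantor set, since $W_{T_e}$ is a free product of four groups of order two.

The endpoints of an edge of $U$ have the same image under $\tau$ unless the edge has an unmarked label $s\in S_e$. In that case the endpoints are $(w,z)$ and $(ws,z)$ with $z\in Z_e$. Their images are joined by the two edges $\epsilon=wW_{T_e}$ and $\epsilon'=wsW_{T_e}$, and we have $(w,z)\in E_\epsilon$ and $(ws,z)\in E_{\epsilon'}$. Thus Lemma~\ref{lem:tree} applies to the $1$-skeleton of $U$.

It follows that a sphere $O$ lies in some $\Lambda(wW_{S_e})$ or in the boundary of some $wU(S_0,Z)$. In the first case $O=\Lambda(wW_{S_e})$ by invariance of domain. To exclude the second case, note that $\Sigma_{S_0}$ is a tree, and that exactly one edge of the convex subcomplex $U(S_0,Z)$ lies over each of its edges $\epsilon$. Apply Lemma~\ref{lem:tree} again, with $E_\epsilon$ the pair of endpoints of that edge. We find that $O$ lies in the boundary of a copy of $Z$, which contradicts admissibility.
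\end{proof}

\subsection{Intersections of limit sets}

\begin{lemma}\label{lem:intersections}
Let each of $T$ and $T'$ be a set of the form $S_x$ or $S_e$. If the cosets $uW_T$ and $u'W_{T'}$ are disjoint, then so are their limit sets. If both contain an element $w$, then
\[\Lambda(uW_T)\cap\Lambda(u'W_{T'})=\Lambda(wW_{T\cap T'}).\]
\end{lemma}
\begin{proof}
The groups $A=uW_Tu^{-1}$ and $B=u'W_{T'}u'^{-1}$ act cocompactly on convex subcomplexes whose boundaries are the two limit sets. Suppose that $\xi$ is in both, and fix a vertex $o$ of $U$. There are $a_n\in A$ and $b_n\in B$ such that $a_no\to\xi$ and the distance from $a_no$ to $b_no$ is bounded. The group $W$ acts freely on the vertices of the locally finite complex $U$, so after passing to a subsequence $a_n^{-1}b_n$ is constant. Then $a_na_1^{-1}=b_nb_1^{-1}$ belongs to $A\cap B$. Hence the intersection of the two limit sets is the limit set of $A\cap B$. Since $W_T\cap W_{T'}=W_{T\cap T'}$, the second statement follows.

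For the first statement, suppose that $A\cap B$ is infinite. Choose the representatives so that $d=u^{-1}u'$ has minimal length in $W_TdW_{T'}$. By~\cite[Lemma~2.25]{AB08},
\[W_T\cap dW_{T'}d^{-1}=W_{T\cap dT'd^{-1}}.\]
So $T\cap dT'd^{-1}$ contains two distinct non-adjacent vertices $s$ and $t$. Distinct generators of $W$ are not conjugate, hence $d$ commutes with $s$ and $t$. The centralizer of a generator is generated by that generator and its neighbors. Therefore $d$ is a product of common neighbors of $s$ and $t$. By Lemma~\ref{lem:nerve} we have $d\in W_T$, and the cosets intersect.
\end{proof}

In particular, the set $\Lambda(wW_{S_x})$ determines both the vertex $x$ and the coset $wW_{S_x}$.

\subsection{Proof of Theorem~\ref{thm:sheets}}

Consider a triangle of spheres. By Proposition~\ref{prop:spheres} and Lemma~\ref{lem:intersections}, its members are the limit sets of three pairwise intersecting cosets $w_iW_{S_{e_i}}$. These cosets span convex subcomplexes of $\Sigma$, so by the Helly property they have a common element $w$. The edges $e_1,e_2,e_3$ are then distinct, and Lemma~\ref{lem:intersections} shows that any two of them share a vertex. If all three shared a vertex $x$, the three spheres would contain $\Lambda(wW_{S_x})$. Hence the edges form a triangle $\delta$ of $X$.

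Conversely, by the same lemma, every $w\in W$ and every triangle $\delta$ of $X$ define a triangle of spheres $[w,\delta]$. Its corners are the sets $\Lambda(wW_{S_x})$ for the three vertices $x$ of $\delta$.

Suppose that $[w,\delta]$ and $[w',\delta']$ have two corners in common. Then $\delta$ and $\delta'$ share two vertices $x$ and $y$, and $w^{-1}w'\in W_{S_x}\cap W_{S_y}=1$. Conversely, $[w,\delta]$ and $[w,\delta']$ have two corners in common whenever $\delta$ and $\delta'$ share an edge. By Definition~\ref{defX:admissible}(4), the sheets are precisely the sets
\[\mathcal S_w=\{[w,\delta]\mid\delta\text{ is a triangle of }X\},\]
they are distinct for distinct $w$, and $x\mapsto\Lambda(wW_{S_x})$ is an isomorphism onto the graph of $\mathcal S_w$. Finally, $(w,g)$ sends $\Lambda(w'W_T)$ to $\Lambda(wg(w')W_{gT})$, which gives the statements about the action. \qed

\section{Double covers along cosets}\label{sec:connections}

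This section constructs the admissible quadruples used in the rest of the article. We first record two known results.

\begin{theorem}\label{thm:smallcancellation}
A group $\Gamma$ with a finite $C'(1/6)$ presentation is hyperbolic and acts geometrically on a CAT(0) cube complex $Z$. Moreover, $\partial Z$ contains no sphere.
\end{theorem}

The cubulation is due to Wise~\cite{Wi04}. By Agol's theorem~\cite{Ag13}, a discrete hyperbolic group acting geometrically on a CAT(0) cube complex has a finite index subgroup acting freely with special quotient. So $\Gamma$ is virtually torsion-free. It acts properly on a contractible $2$-complex, so its virtual cohomological dimension is at most two, and $\dim\partial Z\leq1$ by Bestvina and Mess~\cite{BeMe91}.

\begin{theorem}[Rips construction]\cite{Ri82}\label{thm:Rips}
There is an algorithm with the following input and output. The input is a presentation of a group $Q$ with $p$ generators and $r$ relators. The output is a $C'(1/6)$ presentation of a group $\Gamma$, with $p+2$ generators and $4p+r$ relators, and an epimorphism $\Gamma\to Q$ whose kernel $N$ is generated by the two additional generators $n_1,n_2$. The relators have length greater than six and are not proper powers. In particular, the presentation complex is aspherical and $\Gamma$ is torsion-free.
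\end{theorem}

For the rest of the section, fix $\Gamma$ and $Z$ as in Theorem~\ref{thm:smallcancellation}, a vertex $z_0$ of $Z$, and a tuple $\mathbf k=(k_1,\ldots,k_m)$ of elements of $\Gamma$. Let $K=\langle k_1,\ldots,k_m\rangle$, and let $R$ be the kernel of the corresponding epimorphism from the free group $F_m$ to $K$. Let $\Delta$ be the graph with vertex set $\Gamma$ and an edge $(g,i)$ from $g$ to $gk_i$ for each $g\in\Gamma$ and $1\leq i\leq m$. Its components are copies of the Cayley graph of $K$, one for each left coset.

\begin{definition}[Connections]
A \emph{connection} is a function $\alpha$ from the edges of $\Delta$ to $\Z/2$. For $g\in\Gamma$ and $r\in R$, the \emph{holonomy} $h_\alpha(g,r)$ is the sum of $\alpha$ along the closed path that starts at $g$ and reads $r$. A \emph{gauge transformation} from $\alpha$ to $\beta$ is a pair $(\gamma,f)$, with $\gamma\in\Gamma$ and $f\colon\Gamma\to\Z/2$, such that
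\begin{equation}\label{eq:gauge}
\beta(\gamma g,i)=\alpha(g,i)+f(g)+f(gk_i)\qquad\text{for all } g \text{ and } i.
\end{equation}
\end{definition}

\begin{remark}\label{rem:holonomy}
A $1$-cochain on a graph is a coboundary exactly when it vanishes on closed paths. Hence, given $\gamma$, there is a gauge transformation $(\gamma,f)$ from $\alpha$ to $\beta$ if and only if $h_\beta(\gamma g,r)=h_\alpha(g,r)$ for all $g\in\Gamma$ and $r\in R$.
\end{remark}

\begin{definition}[The graphs of a connection]
Start with the set of vertices $\Gamma\sqcup(\Gamma\times\Z/2)$, and join each $(g,u)$ to $g$ by an edge. For each generator $a$ of $\Gamma$, draw an arrow of kind $a$ from $g$ to $ga$. For each $i$, draw an arrow of kind $i$ from $(g,u)$ to $(gk_i,u+\alpha(g,i))$. Replace every arrow by a path of length four, and call the resulting graph $Y_\alpha$.

Give one color to the vertices in $\Gamma$ and another to those in $\Gamma\times\Z/2$. Color an interior vertex of an arrow by the kind of the arrow together with its position along it. Name the colors by distinct integers greater than one, in a way that does not depend on $\alpha$, and write $\col(y)$ for the color of $y$.

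The graph $X_\alpha$ has vertices $(y,j)$, where $y\in V(Y_\alpha)$ and $1\leq j\leq\col(y)$. Distinct vertices $(y,j)$ and $(y',j')$ are adjacent if $y$ and $y'$ are equal or adjacent. Edges are oriented by the lexicographic order on the pairs $(\col(y),j)$. Finally, set $\pi_\alpha(y,j)=gz_0$ if $y$ is $g$, or $(g,u)$, or an interior vertex of an arrow starting at one of these.
\end{definition}

The graph $Y_\alpha$ is connected, locally finite, simplicial and has no triangles, and adjacent vertices have different colors. Let $G_\alpha$ be its group of color preserving automorphisms. This is a TDLC group for the topology of pointwise convergence. Denote by $W_\alpha$ and $U_\alpha$ the Coxeter group and the cube complex associated to $(X_\alpha,Z,\pi_\alpha)$.

\begin{proposition}\label{prop:connections}
Let $\alpha$ and $\beta$ be connections.
\begin{enumerate}
\item The color preserving isomorphisms $Y_\alpha\to Y_\beta$ correspond bijectively to the gauge transformations $(\gamma,f)$ from $\alpha$ to $\beta$, by the formulas
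\[g\mapsto\gamma g,\qquad (g,u)\mapsto(\gamma g,u+f(g)).\]
Each of them induces an orientation preserving isomorphism $X_\alpha\to X_\beta$ covering the action of $\gamma$ on $Z$, and hence an isomorphism $U_\alpha\to U_\beta$.
\item Every isomorphism $X_\alpha\to X_\beta$ of unoriented graphs descends to a color preserving isomorphism $Y_\alpha\to Y_\beta$.
\item The homomorphism $G_\alpha\to\Gamma$ given by $(\gamma,f)\mapsto\gamma$ has compact open kernel. If $G\leq G_\alpha$ is a closed subgroup whose image has finite index in $\Gamma$, then $(G,X_\alpha,Z,\pi_\alpha)$ is admissible.
\end{enumerate}
\end{proposition}
\begin{proof}
A color preserving isomorphism respects arrows, their kinds and their directions. On $\Gamma$ it commutes with right multiplication by the generators, so it is left multiplication by some $\gamma$. It sends the two neighbors $(g,0),(g,1)$ of $g$ to the corresponding neighbors of $\gamma g$, and this defines $f(g)$. Equation~\eqref{eq:gauge} says exactly that arrows of kind $i$ are preserved. The induced map on $X_\alpha$ keeps the index $j$, and Remark~\ref{rem:natural} applies. This proves (1).

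The \emph{closed neighborhood} of a vertex consists of the vertex and its neighbors. In a connected triangle-free graph with more than two vertices, distinct vertices have distinct closed neighborhoods. Hence $(y,j)$ and $(y',j')$ have the same closed neighborhood in $X_\alpha$ if and only if $y=y'$. So an isomorphism $X_\alpha\to X_\beta$ descends to $Y_\alpha\to Y_\beta$. It preserves the cardinalities of the fibers, which are the colors. This proves (2).

The kernel of $G_\alpha\to\Gamma$ is the stabilizer of the vertex $1$ of $Y_\alpha$, so it is compact and open. It follows that $G$ acts geometrically on $Z$, on $Y_\alpha$ and on $X_\alpha$. It remains to check Definition~\ref{defX:admissible}(4). Each edge of $Y_\alpha$ defines a complete subgraph of $X_\alpha$ with at least four vertices. Every edge and every triangle of $X_\alpha$ lies in one of these subgraphs, because $Y_\alpha$ has no triangles. The subgraphs defined by two edges with a common vertex share an edge, because colors are at least two. The condition now follows from the connectivity of $Y_\alpha$.
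\end{proof}

Suppose that $\alpha$ is invariant under left multiplication by a finite index subgroup $\Gamma_1\leq\Gamma$. Then $\gamma\mapsto(\gamma,0)$ embeds $\Gamma_1$ as a discrete subgroup of $G_\alpha$. By Theorem~\ref{thm:geometry}, the group $W_\alpha\rtimes\Gamma_1$ is a discrete hyperbolic group acting geometrically on $U_\alpha$.

\begin{lemma}\label{lem:effective}
Suppose that $\Gamma$ is torsion-free, that $\Gamma_1$ is the kernel of a given homomorphism from $\Gamma$ to a finite group, and that $\alpha$ is $\Gamma_1$-invariant. From these data, the presentation of $\Gamma$, and words representing $\mathbf k$, one can compute a finite presentation of a torsion-free finite index subgroup $H(\alpha,\Gamma_1)$ of $W_\alpha\rtimes\Gamma_1$.
\end{lemma}
\begin{proof}
The Reidemeister-Schreier process gives a transversal and a finite presentation for $\Gamma_1$. This group acts freely on the vertices of the nerve $L$ of $W_\alpha$. From the definitions one lists representatives $s_1,\ldots,s_p$ of the orbits of vertices, and representatives $\{s_i,\gamma s_j\}$ of the orbits of edges. A presentation of $W_\alpha\rtimes\Gamma_1$ is obtained from that of $\Gamma_1$ by adding the generators $s_i$, the relators $s_i^2$, and a relator $[s_i,\gamma s_j\gamma^{-1}]$ for each listed edge.

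Let $H(\alpha,\Gamma_1)$ be the kernel of the homomorphism to $(\Z/2)^p$ that kills $\Gamma_1$ and sends $s_i$ to the $i$-th basis vector. Its presentation is again computable. A non-trivial torsion element of $W_\alpha\rtimes\Gamma_1$ lies in $W_\alpha$, so it is conjugate to the product of the vertices of a non-empty simplex of $L$. These vertices are in distinct orbits: at most one is marked, and the others occupy distinct positions in $P$. Hence the element is not in the kernel.
\end{proof}

\section{Continuum many hyperbolic groups}\label{sec:continuum}

In this section we prove Proposition~\ref{propX:graphs}, which is the combination of Proposition~\ref{prop:continuum} and Lemma~\ref{lem:incoherent}. We then construct the simple groups of Theorem~\ref{thmX:main}.

\subsection{Proof of Proposition~\ref{propX:graphs}}

\begin{proposition}\label{prop:continuum}
Let $\Gamma$ be a finitely presented $C'(1/6)$ group with a finitely generated subgroup $K$ such that $H_2(K;\Z/2)$ is infinite. Then there are continuum many connections $\alpha$ for which $G_\alpha\to\Gamma$ is surjective and the unoriented graphs $X_\alpha$ are pairwise non-isomorphic. The quadruples $(G_\alpha,X_\alpha,Z,\pi_\alpha)$ are admissible.
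\end{proposition}
\begin{proof}
Let $\mathbf k$ generate $K$. The space $H^2(K;\Z/2)$ is dual to a space of countably infinite dimension, so it has the cardinality of the continuum. By the five-term exact sequence of $K=F_m/R$, it is a quotient of the group of homomorphisms $\lambda\colon R\to\Z/2$ invariant under conjugation by $F_m$. So there are continuum many such $\lambda$.

Choose a vertex $g_0$ in each component of $\Delta$. Reading labels identifies $\pi_1(\Delta,g_0)$ with $R$, so there is a connection $\alpha_\lambda$ with holonomy $\lambda$ at each chosen vertex. If $g$ is the endpoint of the path from $g_0$ that reads $v\in F_m$, then
\[h_{\alpha_\lambda}(g,r)=h_{\alpha_\lambda}(g_0,vrv^{-1})=\lambda(r).\]
By Remark~\ref{rem:holonomy}, every $\gamma\in\Gamma$ is part of a gauge transformation from $\alpha_\lambda$ to itself, and there is no gauge transformation from $\alpha_\lambda$ to $\alpha_\mu$ when $\lambda\neq\mu$. The conclusion follows from Proposition~\ref{prop:connections}.
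\end{proof}

\begin{lemma}\label{lem:incoherent}
There is a finitely presented $C'(1/6)$ group $\Gamma$, generated by elements of finite order, with a finitely generated subgroup $K$ such that $H_2(K;\Z/2)$ is infinite.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:Rips} applied to $Q=\Z$ gives a sequence $1\to K\to\Gamma_0\to\Z\to1$, where $K$ is finitely generated and $\Gamma_0$ has an aspherical presentation with three generators and four relators. Thus $\chi(\Gamma_0)=2$, and $H_i(K;\Z/2)$ is finite for $i\leq 1$ and zero for $i\geq3$. If $H_2(K;\Z/2)$ were also finite, the Wang sequence would give $\chi(\Gamma_0)=0$. Hence it is infinite.

For each of the three generators $a$, add a generator $u_a$ and the relators $u_a^7$ and $(u_aa)^7$. All new pieces have length one, so the resulting presentation is $C'(1/6)$. The group $\Gamma$ that it defines is generated by the torsion elements $u_a$ and $u_aa$. It is obtained from $\Gamma_0$ by amalgamating a copy of $\Z/7\ast\Z/7$ along each infinite cyclic group $\langle a\rangle$, so it contains $K$.
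\end{proof}

\subsection{Simple groups}

We recall a case of a construction of Smith. Let $M\leq\Sym(\Omega)$ be a permutation group of a countably infinite set, and let $\mathcal T$ be the biregular tree with degrees $|\Omega|$ and $3$. A legal coloring of $\mathcal T$ provides, for each vertex $v$ of infinite degree, a bijection $\ell_v$ from the edges at $v$ to $\Omega$. The \emph{box product} $M\boxtimes\Sym(3)$ is the group of automorphisms $g$ of $\mathcal T$ such that $\ell_{gv}\,g\,\ell_v^{-1}\in M$ for all such $v$.

\begin{theorem}\cite{Sm17}\label{thm:Smith}
The stabilizer of a vertex in $M\boxtimes\Sym(3)$ induces on the adjacent edges the group $M$ or $\Sym(3)$, according to the degree. If $M$ is generated by its point stabilizers, then $M\boxtimes\Sym(3)$ is abstractly simple.
\end{theorem}

\begin{proposition}\label{prop:simple}
Let $(G,X,Z,\pi)$ be an admissible quadruple such that $G$ is generated by compact subgroups. Then there is an abstractly simple unimodular TDLC group acting geometrically on a hyperbolic CAT(0) cube complex $U^*$ such that $\partial U^*$ has a sheet, and the graph of each of its sheets is isomorphic to $X$.
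\end{proposition}
\begin{proof}
Let $U'$ be the cubical subdivision of $U$, let $\Omega$ be its vertex set, and let $M$ be the image of $\widehat G$ in $\Sym(\Omega)$. Point stabilizers in $M$ are compact, so $M$ is closed. The group $\widehat G$ is generated by compact subgroups. Each of these has a finite orbit in $U$, so it stabilizes a cube and fixes a point of $\Omega$. By Theorem~\ref{thm:Smith}, the group $G^*=M\boxtimes\Sym(3)$ is simple.

Replace each vertex $v$ of infinite degree of $\mathcal T$ by a copy of $U'$, attaching each edge $\epsilon$ at $v$ to the vertex $\ell_v(\epsilon)$. The result $U^*$ is a locally finite cube complex. It consists of copies of $U'$ and single vertices joined by separating edges, so it is CAT(0) and hyperbolic. The group $G^*$ acts on $U^*$, and it is a closed subgroup of $\Aut(U^*)$ because $M$ is closed. Hence $G^*$ is a TDLC group with compact open vertex stabilizers. It permutes the copies of $U'$ transitively, since $\Sym(3)$ is transitive, and the stabilizer of a copy induces $M$ on it. So the action is geometric. Being simple and non-abelian, $G^*$ is unimodular.

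By Lemma~\ref{lem:tree}, every sphere in $\partial U^*$ lies in the boundary of a copy of $U'$. Distinct copies are separated by an edge, so their boundaries are disjoint. Therefore the sheets of $\partial U^*$ are the sheets of these copies of $\partial U$, and Theorem~\ref{thm:sheets} applies.
\end{proof}

Each group $G_\lambda$ of Proposition~\ref{propX:graphs} is generated by the preimages of the finite subgroups of $\Gamma$, which are compact. Proposition~\ref{prop:simple} therefore gives continuum many simple hyperbolic groups with pairwise non-homeomorphic boundaries. This completes the proof of Theorem~\ref{thmX:main}.

\section{The quasi-isometry problem}\label{sec:QI}

Theorem~\ref{thmX:QI} is the case of the following result in which $E$ is not recursive.

\begin{theorem}\label{thm:QI}
Let $E\subseteq\N$ be recursively enumerable. There are a torsion-free hyperbolic group $H$ and a recursive sequence of finite presentations of torsion-free hyperbolic groups $H_n$, all acting geometrically on CAT(0) cube complexes, such that:
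\begin{enumerate}
\item if $n\notin E$, then $H_n$ and $H$ act geometrically on the same cube complex;
\item if $n\in E$, then $\partial H_n$ and $\partial H$ are not homeomorphic.
\end{enumerate}
\end{theorem}

\subsection{A sequence of periodic connections}

Let $F$ be the free group on $x$ and $y$, and let
\[w_m=[y,\,x^{10^m}yx^{-10^m}].\]
Define $\rho_n\colon F\to\Sym(\Z/10^{n+1})$ by sending $x$ to the translation by one and $y$ to the transposition of $0$ and $10^n$. The two transpositions in the commutator $\rho_n(w_m)$ have disjoint supports if $m<n$, share exactly one point if $m=n$, and coincide if $m>n$. Hence
\begin{equation}\label{eq:rho}
\rho_n(w_m)\neq1\quad\text{if and only if}\quad m=n.
\end{equation}

The group
\[B=\langle x,y,t\mid [t,w_m]\text{ for }m\in E\rangle\]
is recursively presented, so by Higman's theorem~\cite{Hi61} it embeds in a finitely presented group $Q_0$. Together with the homomorphism $B\to F$ that kills $t$, this gives an embedding of $B$ in $Q=Q_0\times F$. Let $1\to N\to\Gamma\to Q\to1$ be given by Theorem~\ref{thm:Rips}. Choose lifts $\tilde x,\tilde y,\tilde t\in\Gamma$ of $x,y,t\in B$, and set
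\[\mathbf k=(n_1,n_2,\tilde x,\tilde y,\tilde t\,).\]
Then $K$ is the preimage of $B$. None of these objects depends on $n$.

Let $\phi_n$ be the composition $\Gamma\to Q\to F\to\rho_n(F)$ and let $\Gamma_n$ be its kernel. Define a $\Gamma_n$-invariant connection by
\[\alpha_n(g,i)=\begin{cases}1&\text{if } i=5\text{ and }\phi_n(g)=1,\\ 0&\text{otherwise.}\end{cases}\]

\begin{lemma}\label{lem:flat}
The holonomy of $\alpha_n$ vanishes identically if and only if $n\notin E$.
\end{lemma}
\begin{proof}
Suppose that $n\in E$, and write $\tilde w=w_n(\tilde x,\tilde y)$. The element $\tilde t\tilde w\tilde t^{-1}\tilde w^{-1}$ lies in $N$. So the path in $\Delta$ that starts at $1$ and reads this word can be closed up by edges with $i\in\{1,2\}$. The closed path crosses two edges with $i=5$. Since $\phi_n(\tilde t)=1$, their initial vertices have images $1$ and $\rho_n(w_n)$ under $\phi_n$. By~\eqref{eq:rho}, its holonomy is $1$.

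Suppose that $n\notin E$. Let $x$ and $y$ act on the right of $\rho_n(F)\times\Z/2$ by multiplication on the first factor. Let $t$ exchange $(1,0)$ and $(1,1)$ and fix all other points. By~\eqref{eq:rho}, every $w_m$ with $m\in E$ acts trivially. So this defines an action of $B$, and hence of $K$. For all $g$, $u$ and $i$,
\[(\phi_n(g),u)\cdot k_i=(\phi_n(gk_i),\,u+\alpha_n(g,i)).\]
A word $r\in R$ therefore sends $(\phi_n(g),0)$ to $(\phi_n(g),h_{\alpha_n}(g,r))$. It acts trivially, so the holonomy is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:QI}}

Let $0$ denote the zero connection. With the notation of Lemma~\ref{lem:effective}, let $H=H(0,\Gamma)$ and $H_n=H(\alpha_n,\Gamma_n)$. By that lemma, a presentation of $H_n$ can be computed from $n$. By Lemma~\ref{lem:flat} and Remark~\ref{rem:holonomy}, there is a gauge transformation from $\alpha_n$ to $0$ exactly when $n\notin E$. In that case $U_{\alpha_n}$ and $U_0$ are isomorphic by Proposition~\ref{prop:connections}(1). If $n\in E$, the graphs $X_{\alpha_n}$ and $X_0$ are not isomorphic by Proposition~\ref{prop:connections}(2), and Theorem~\ref{thmX:rigidity} shows that the boundaries are not homeomorphic. \qed

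\section{Commensurability and common finite covers}\label{sec:comm}

This section deduces Theorem~\ref{thmX:comm} from the following result.

\begin{theorem}\label{thm:comm}
There is an algorithm that, given a finite presentation of a group $Q$ and a word representing an element $q$ of infinite order, produces finite presentations of torsion-free hyperbolic groups $H$ and $H'$ such that:
\begin{enumerate}
\item $H$ and $H'$ act geometrically on the same CAT(0) cube complex;
\item $H$ and $H'$ are commensurable if and only if $q$ has even order in some finite quotient of $Q$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:comm}}

Let $1\to N\to\Gamma\to Q\to1$ be given by Theorem~\ref{thm:Rips}, let $\tilde q$ be a lift of $q$, and let $\mathbf k=(n_1,n_2,\tilde q)$. Let $\alpha$ be the zero connection, and let $\beta(g,i)=1$ exactly when $i=3$. Both are $\Gamma$-invariant. Set $H=H(\alpha,\Gamma)$ and $H'=H(\beta,\Gamma)$, as in Lemma~\ref{lem:effective}.

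By~\eqref{eq:gauge}, a pair $(\gamma,f)$ is a gauge transformation from $\alpha$ to $\beta$ if and only if $f$ is pulled back from a function $\bar f\colon Q\to\Z/2$ satisfying
\begin{equation}\label{eq:alternating}
\bar f(xq)=\bar f(x)+1\qquad\text{for all }x.
\end{equation}
In any group, a function with this property exists exactly when $q$ has infinite or even order, as one sees by considering each coset of $\langle q\rangle$. Hence $U_\alpha$ and $U_\beta$ are isomorphic by Proposition~\ref{prop:connections}(1), which proves the first statement.

Suppose that $q$ has even order in a finite quotient of $Q$. Solve~\eqref{eq:alternating} in that quotient. The resulting $f$ is invariant under a finite index subgroup $\Gamma_1\leq\Gamma$, so the isomorphism $X_\alpha\to X_\beta$ induced by $(1,f)$ is $\Gamma_1$-equivariant. Then $W_\alpha\rtimes\Gamma_1$ and $W_\beta\rtimes\Gamma_1$ are isomorphic, and $H$ and $H'$ are commensurable.

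Conversely, suppose that $H$ and $H'$ are commensurable. By Theorem~\ref{thmX:rigidity}(2), there is an isomorphism $X_\alpha\to X_\beta$ that is equivariant for an isomorphism $\theta\colon\Gamma_1\to\Gamma_2$ between finite index subgroups of $\Gamma$. By Proposition~\ref{prop:connections}, it descends to a $\theta$-equivariant isomorphism $Y_\alpha\to Y_\beta$ given by a gauge transformation $(\gamma,f)$. For $h\in\Gamma_1$, equivariance at the vertex $(g,0)$ reads
\[(\gamma hg,\,f(hg))=(\theta(h)\gamma g,\,f(g)).\]
So $f$ is $\Gamma_1$-invariant, and $\bar f$ factors through a finite quotient of $Q$. By~\eqref{eq:alternating}, the order of $q$ in that quotient is even. \qed

\subsection{Proof of Theorem~\ref{thmX:comm}}

Let $J$ be Higman's group~\cite{Hi51}. It is finitely presented, has no non-trivial finite quotient, and its standard generators have infinite order. Apply Theorem~\ref{thm:comm} with $Q=J$ and $q$ one of these generators. We obtain two hyperbolic groups that are not commensurable and act geometrically on the same CAT(0) cube complex. By Agol's theorem, each has a finite index subgroup acting freely with special quotient. These two quotients prove the first statement.

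Bridson and Wilton~\cite{BW15} proved that no algorithm decides whether a finitely presented group $B$ has a non-trivial finite quotient. Given $B$, let $b_1,\ldots,b_k$ be the generators of $B\ast J$, and set
\[Q=B\ast J\ast F(t_1,\ldots,t_k),\qquad q=[t_1,b_1]\cdots[t_k,b_k].\]
For any non-trivial quotient $A$ of $B\ast J$, the image of $q$ in $A\ast F(t_1,\ldots,t_k)$ has infinite order. Indeed, after deleting the trivial commutators it is cyclically reduced of length at least four. In particular, $q$ has infinite order in $Q$.

If $B$ has no non-trivial finite quotient, then neither does $B\ast J$, and $q$ is trivial in every finite quotient of $Q$. Otherwise take $A$ finite and non-trivial. Then $A\ast F(t_1,\ldots,t_k)$ has a normal free subgroup $\Phi$ of finite index, which contains a non-trivial power of the image of $q$. Free groups are residually finite $2$-groups, so this power lies outside some characteristic subgroup $\Phi_0\leq\Phi$ of index a power of two. The image of $q$ modulo $\Phi_0$ has even order.

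Therefore the two groups produced by Theorem~\ref{thm:comm} are commensurable if and only if $B$ has a non-trivial finite quotient. This proves the second statement. \qed

\end{document}
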